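# Wall-crossing and positivity for spectral curves of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach refined BPS invariants to every smooth $\mathrm{SL}_n$-spectral curve over a compact Riemann surface of genus at least two. They have the support property, satisfy the motivic Kontsevich–Soibelman wall-crossing formula, and are determined by their values on the vanishing cycles of nodal curves. We prove that off the walls they are Laurent polynomials with non-negative integer coefficients. Existence follows from a Lefschetz-type extension theorem for wall-crossing structures. Positivity follows from a variant of the attractor flow that keeps away from the singular points of the discriminant.

## 1. Introduction

Every smooth spectral curve of an $\mathrm{SL}_n$-Hitchin system is expected to carry BPS invariants, indexed by homology classes, whose jumps obey the wall-crossing formula of Kontsevich and Soibelman [KS1]. For $n=2$ the invariants count saddle connections and ring domains of a quadratic differential. In this case the formula follows from Donaldson–Thomas theory, by Bridgeland–Smith [BS] and, for holomorphic differentials, by Haiden [Hai]. Horn and Möller [HM] gave a direct proof by spectral networks in the infinite area case and a conditional one in the finite area case. They raise the problem of proving the formula for $n>2$.

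For $n>2$ there are three proposed definitions of the invariants. They should count finite webs on the surface [GMN3], stable objects in a Calabi–Yau category, or attractor trees in the Hitchin base [KS2]. The invariants should moreover have a refinement by a spin variable $y$, with non-negative coefficients. This is part of the positivity conjectures of Gaiotto, Moore and Neitzke [GMN2].

In this paper we construct the refined invariants in every rank over compact surfaces, and we prove the wall-crossing formula and positivity for them.

**The setup and the main theorem.** Fix $g\ge2$ and $n\ge 2$. Let $B$ be the vector bundle over Teichmüller space whose fiber over a curve $C$ is the Hitchin base $B_C=\bigoplus_{k=2}^nH^0(C,\omega_C^k)$. A point $b=(C,\phi_2,\dots,\phi_n)$ defines the spectral curve
$$\Sigma_b=\{\lambda^n+\phi_2\lambda^{n-2}+\dots+\phi_n=0\}\subset T^*C .$$
Let $D\subset B$ be the locus of singular spectral curves, and put $B^\circ=B\setminus D$. Over $B^\circ$ we have the charge lattice $\Gamma=\ker(H_1(\Sigma_b,\mathbb Z)\to H_1(C,\mathbb Z))$ with its intersection form, and the central charge $Z_\gamma=\int_\gamma\lambda$.

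We work in the quantum torus over $\mathbb Q(y)$, with $x^\alpha x^\beta=y^{\langle\alpha,\beta\rangle}x^{\alpha+\beta}$. Given elements $\Omega_b(\gamma;y)\in\mathbb Q(y)$, each ray $\ell\subset\mathbb C^*$ determines a series
$$S_\ell(b)=\exp\sum_{Z_\gamma(b)\in\ell}\ \sum_{k\ge1}\frac{(-1)^{k-1}\,\Omega_b(\gamma;-(-y)^k)}{k\,(y^k-y^{-k})}\,x^{k\gamma}.\tag{1.1}$$
A class with $\Omega=1$ contributes the quantum dilogarithm $\mathbb E(x^\gamma)$. The ray is *active* if $S_\ell(b)\neq1$. It has *rank one* if the classes contributing to it are proportional. For an acute sector $\Delta$, let $S_\Delta(b)$ be the product of the $S_\ell(b)$ for $\ell\subset\Delta$, in clockwise order from left to right.

A *wall-crossing structure* is a family $\Omega_b$ that is continuous in the sense of [KS1]; see Definition 2.1. We call it *normalized* if the following holds whenever $\Sigma_p$ has only nodes, with vanishing cycles $\delta_1,\dots,\delta_m$. There is $\epsilon>0$ such that, for $b$ near $p$,
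$$\Omega_b(\gamma)=\#\{j:\gamma=\pm\delta_j\}\qquad\text{if }|Z_\gamma(b)|<\epsilon .$$

**Theorem 1.1.** *There is a unique normalized wall-crossing structure on $B^\circ$. Its restriction to a fiber $B_C^\circ$ is the unique normalized structure there. It has the following properties.*

- *i) Support property: locally uniformly in $b$, the classes with $\Omega_b(\gamma)\ne0$ satisfy $|\gamma|\le \mathrm{const}\cdot|Z_\gamma(b)|$.*
- *ii) Wall-crossing: $S_\Delta(b)$ is covariantly constant along every path in $B^\circ$ on which the boundary rays of $\Delta$ are never active.*
- *iii) Integrality and positivity: if $Z_\gamma(b)$ lies on a ray of rank one, then*
$$\Omega_b(\gamma;y)=\Omega_b(\gamma;y^{-1})\in\mathbb N[y,y^{-1}].$$

All rays have rank one for $b$ outside a countable union of real hypersurfaces. By uniqueness, the structure is invariant under the mapping class group.

Putting $[\gamma]=-x^\gamma/(y-y^{-1})$ and letting $y\to-1$ turns the commutator into the Poisson bracket of the twisted torus. It turns $\log S_\ell$ into $-\sum_\gamma\Omega(\gamma;-1)\sum_k[k\gamma]/k^2$. Thus ii) specializes to a wall-crossing formula of the form of [HM, Theorem 1.1], in every rank and for finite area.

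For $n=2$, the refined counts of [Hai] form a normalized wall-crossing structure, so they are our invariants. For $n>2$ we do not prove that our invariants count webs or stable objects. However, any refined count that satisfies wall-crossing and is normalized must agree with them.

**Earlier approaches.** Kontsevich and Soibelman [KS2, Section 4] proposed to define the invariants by the attractor flow of [Den], with initial data on the discriminant. This requires finiteness assumptions on attractor trees. The method is best understood over bases of dimension one, where the discriminant is discrete; see [Lin, Bou, BDLP], and [Wa] for an example of dimension two. A Hitchin base contains very singular curves, among them non-reduced ones, and near these a tree of small mass might branch infinitely often.

For spectral networks of higher rank there are existence results [Kuw, CN] and explicit examples [KT]. We know of no earlier construction of the refined invariants for $n>2$ over a compact surface, nor of a proof of their positivity.

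**Extension and positivity.** We separate existence from the attractor flow. The proof has three ingredients.

- i) The lightest class on which two wall-crossing structures differ defines a plurisubharmonic function. This gives uniqueness, and it lets us ignore subsets of codimension two when comparing structures.
- ii) A generic projective plane misses all strata of codimension three. On such a plane we construct the structure by raising a mass cutoff. All critical points encountered have index at least two, so no obstruction arises. The model is the Morse-theoretic proof of the Lefschetz theorem [AF], together with the bumping method of [AG].
- iii) By a theorem of Davison and Mandel [DM], a failure of positivity propagates down the attractor flow. We show that a generic such path must become massless at a point of the discriminant. Adding a radial term confines the flow to a level set around that point, and this gives a contradiction.

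The outcomes are two general results, Theorem 3.1 on extension and Theorem 5.1 on positivity. Neither refers to spectral curves. We apply them to Hitchin systems in Section 6.

**Outlook.** The strong form of the conjecture in [GMN2] says that $\Omega(\gamma;y)$ is the character of a representation of $\mathrm{SU}(2)$. Our proof would give this as soon as the corresponding strengthening of Theorem 2.6, expected in [DM], is available. To treat other groups or other conical Seiberg–Witten geometries, one has to provide local models along the strata of codimension at most two.

## 2. Preliminaries

This section sets up wall-crossing structures with a mass cutoff, following [KS1, Section 2]. Let $M$ be a complex manifold, let $\Gamma$ be a local system of lattices with a flat integral skew form, and let $Z$ be a holomorphic central charge.

### 2.1. Truncated wall-crossing structures

A *charge* is a pair $(b,\gamma)$ with $\gamma\in\Gamma_b$. Its *mass* is $|Z_\gamma(b)|$. We write
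$$S_\ell(b)=\exp\sum_{Z_\gamma(b)\in\ell}a_b(\gamma)x^\gamma .$$
By (1.1), the functions $a_b$ and $\Omega_b$ determine each other by induction on divisibility. A charge is *active* if $a_b(\gamma)\ne0$.

Suppose that only finitely many classes of mass at most $L$ are active at $b_0$. Modulo monomials of larger mass, $S_\ell(b_0)$ lies in a nilpotent group that involves finitely many classes. For $b$ near $b_0$ it is therefore, in a unique way, a clockwise product of exponentials, each supported on one ray for $Z(b)$. We call this its *refactorization* at $b$.

**Definition 2.1.** Let $\varphi:M\to(0,\infty]$ be continuous. A *structure below $\varphi$* is a $\mathbb Q(y)$-valued function $a$ on the charges with $|Z_\gamma(b)|<\varphi(b)$, such that for all $b_0$ and all $L<\varphi(b_0)$:

- (W1) On some neighborhood of $b_0$, only finitely many classes occur in active charges of mass at most $L$.
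- (W2) If $Z_\gamma(b_0)\in\ell$ has modulus at most $L$, then for $b$ near $b_0$ the value $a_b(\gamma)$ is given by the refactorization of $S_\ell(b_0)$. If $Z_\gamma(b_0)=0$, then $a_b(\gamma)=0$ near $b_0$.

A *wall-crossing structure* is a structure below $\infty$.

A *decomposition* of $\gamma$ at $b_0$ is an expression $\gamma=\beta_1+\dots+\beta_k$ with $k\ge2$, in which the $\beta_i$ are active at $b_0$ and lie on one ray. Condition (W2) has the form
$$a_b(\gamma)x^\gamma=a_{b_0}(\gamma)x^\gamma+\sum_{\text{decompositions}}\bigl(\text{iterated commutators of the }a_{b_0}(\beta_i)x^{\beta_i}\bigr),\tag{2.1}$$
with rational coefficients that depend only on the order of the rays at $b$. In particular, the masses of active charges are locally bounded below.

A structure is constant along any path on which $Z$ changes by a scalar factor. So the definition also makes sense if $Z$ takes values in a hermitian line bundle. Structures can be glued and pulled back. They can be pushed forward along lattice maps that preserve the form and $Z$. Structures supported on mutually orthogonal lattices can be added.

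**Lemma 2.2.** *Let $a_0$ be a finitely supported function on the classes with $0<|Z_\gamma(b_0)|\le L$. Near $b_0$ there is a structure below some $L'>L$ that takes these values at $b_0$. It is unique after shrinking $L'$ and the neighborhood. If $\gamma$ has mass exactly $L$, then adding a constant to $a_0(\gamma)$ adds this constant to $a_b(\gamma)$ and changes nothing else.*

*Proof.* Consider the sums of elements of the support that lie on a common ray. Let $\Pi$ be the finite set of such sums of mass at most $L$. Choose $L''>L'>L$ such that no such sum has mass in $(L,L'']$.

Define $a_b$ on $\Pi$ by refactorization, and by zero elsewhere. For $b$ near $b_0$, the factors coming from different rays lie in disjoint sectors. Moreover, a sum of elements of $\Pi$ on a common ray at $b$ is again in $\Pi$ if its mass is less than $L'$. Refactorizing first at $b$ and then at a nearby $b'$ gives a factorization at $b'$, so (W2) holds by uniqueness of factorizations.

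Uniqueness follows from (W1) and (W2). The last claim holds because $x^\gamma$ is central modulo masses larger than $L$. ∎

**Lemma 2.3.** *Every wall-crossing structure satisfies Theorem 1.1 ii). If $\gamma\mapsto dZ_\gamma$ is injective on $\Gamma_b\otimes\mathbb R$ for all $b$, it also satisfies Theorem 1.1 i).*

*Proof.* Near a point $b_0$ of the path, a given coefficient of $S_\Delta(b)$ involves finitely many classes. They lie on rays that are active at $b_0$, hence not on $\partial\Delta$. By (W2) the coefficient is locally constant.

For i), let $\chi\ge0$ be a bump function in a coordinate ball, on which $|dZ_\gamma|\ge c|\gamma|$. Choose $\eta>0$ with $\eta|d\chi|<c$. We show that no active charge satisfies
$$|Z_\gamma(b)|\le\eta\,\chi(b)\,|\gamma|.\tag{2.2}$$
If a class satisfies (2.2) and has a decomposition, then one of its summands satisfies (2.2). So if there is an active charge satisfying (2.2), then by (W1) and (2.1) there is one of least mass, and it has no decomposition. It therefore stays active nearby. Moving in the direction of steepest descent of $|Z_\gamma|$ preserves (2.2) and lowers the mass, a contradiction. ∎

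### 2.2. The lightest difference

For two structures $a,a'$ below $\varphi$ we define the *difference function*
$$f(b)=\min\bigl(\{\varphi(b)\}\cup\{|Z_\gamma(b)|:a_b(\gamma)\ne a'_b(\gamma)\}\bigr).$$

**Lemma 2.4.** *The function $f$ is positive and continuous. Near a point where $f<\varphi$, it is the minimum of finitely many functions $|Z_\gamma|$. In particular, $-\log f$ is plurisubharmonic if $\varphi$ is constant.*

*The same holds if the condition $a_b(\gamma)\neq a'_b(\gamma)$ is replaced by "$\gamma$ is active and $\gamma\notin\Lambda$", for a local subsystem $\Lambda$.*

*Proof.* Near $b_0$, and below any level $L<\varphi(b_0)$, only finitely many classes matter. By (2.1), a class of mass less than $f(b_0)$ does not contribute near $b_0$. A class of mass $f(b_0)<\varphi(b_0)$ has the same decompositions for $a$ and $a'$, with the same values on the summands. Hence $a_b(\gamma)-a'_b(\gamma)$ is constant near $b_0$. This proves the first statement.

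For the second, note that a class outside $\Lambda$ of mass at most $f(b_0)$ has no decomposition. ∎

Let $D$ be a hypersurface in a complex manifold $U$. Two structures on $U\setminus D$, each below a constant, *agree at* $p\in D$ if they coincide below some $\epsilon>0$ near $p$. This means that $-\log f$ is bounded above near $p$. We say that a property holds at *general* points of $D$ if it holds outside an analytic subset of codimension two in $U$.

A plurisubharmonic function extends across a hypersurface near which it is bounded above. It always extends across an analytic subset of codimension two [GR]. We obtain:

**Corollary 2.5.** *Two structures that agree at general points of $D$ agree at all points of $D$.*

### 2.3. Factorization in rank two

Let $\Gamma_2$ be a lattice of rank two with a non-zero form. Order the rational rays $\rho$ of a strictly convex cone in $\Gamma_2\otimes\mathbb R$ by putting $\alpha$ before $\beta$ if $\langle\alpha,\beta\rangle>0$. Let $\Omega^-$ be a finitely supported function on the non-zero lattice points of the cone. With ray factors as in (1.1), define $\Omega^+$ by
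$$\prod_{\rho\text{ increasing}}S^-_\rho=\prod_{\rho\text{ decreasing}}S^+_\rho .\tag{2.3}$$
The basic example is the pentagon identity, see [Kel]. For $\langle\alpha,\beta\rangle=1$ it reads
$$\mathbb E(x^\alpha)\,\mathbb E(x^\beta)=\mathbb E(x^\beta)\,\mathbb E(x^{\alpha+\beta})\,\mathbb E(x^\alpha).\tag{2.4}$$
We use the two-dimensional case of the positivity theorem for quantum scattering diagrams.

**Theorem 2.6** ([DM, Theorem 2.15]). *If $\Omega^-$ takes values in $\mathbb N[y^{\pm1}]$, then so does $\Omega^+$.*

## 3. Extending wall-crossing structures from the discriminant

In this section we show that a structure given near the discriminant, for small masses and outside codimension three, extends to the whole base.

### 3.1. Conical families and seeds

A *conical family* consists of the following data.

- A holomorphic vector bundle $B$ over a complex manifold, with a linear $\mathbb C^*$-action of positive weights on the fibers.
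- An invariant hypersurface $D\subset B$ that contains no fiber.
- On $B^\circ=B\setminus D$, an equivariant local system $\Gamma$ as in Section 2, with a holomorphic central charge that is homogeneous of some integer degree $e>0$.

Let $D_3\subset D$ be an invariant closed analytic subset that contains the zero section and has codimension at least three in each fiber. A *seed* assigns to each $p\in D\setminus D_3$ a neighborhood $U_p$ and a structure $s^p$ below a constant on $U_p\setminus D$. We require that any two $\mathbb C^*$-translates of these structures agree at the general points of $D$ in their common domain. By Corollary 2.5 they then agree at all points of $D$ in that domain.

**Theorem 3.1.** *For every seed there is a wall-crossing structure on $B^\circ$ that agrees with $s^p$ at $p$ for all $p\in D\setminus D_3$. Two wall-crossing structures on $B^\circ$ that agree at general points of $D$ are equal.*

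Uniqueness is immediate. By Corollary 2.5 the difference function is bounded below near the zero section. It also satisfies $f(tb)=|t|^ef(b)$, so $f=\infty$.

Existence is therefore a local question on the base of the bundle. We may assume that $B=M\times\mathbb C^r$ and $D=\{\psi=0\}$, with $\psi$ homogeneous of degree $d$.

### 3.2. The case of a plane

Let $\iota$ be an equivariant polynomial map from $\mathbb C^3$, with weights one, to a fiber of $B$. Assume that
$$\iota^{-1}(D_3)=\{0\},\qquad \psi\circ\iota\ne0.\tag{3.1}$$
Then $\psi$ becomes a section of $\mathcal O(d)$ on $\mathbb P^2$, with zero curve $D_\iota$. The $Z_\gamma$ become local sections of $\mathcal O(e)$. We use Fubini–Study norms.

Fix $0<\epsilon<e/d$, and put $\varphi=|\psi|^\epsilon\exp\chi$, where $\chi$ is a $C^2$-small smooth function. The *level* of a charge is $h_\gamma=|Z_\gamma|/\varphi$. Where $Z_\gamma\neq0$ we have
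$$dd^c(-\log h_\gamma)=(e-\epsilon d)\,\omega_{FS}+dd^c\chi>0,\tag{3.2}$$
and this form does not depend on $\gamma$. We exploit this through the following lemma.

**Lemma 3.2.** *Let $u\ge0$ be continuous on the closed ball of radius $\rho$ about $z_0\in\mathbb C^2$, with $u(z_0)>0$. Suppose that $u-c|z|^2$ is strictly plurisubharmonic where $u>0$, for some $c>0$. Then on every algebraic curve through $z_0$, the function $u$ takes a value at least $c\rho^2$.*

*Proof.* Otherwise the restriction of $u-c|z-z_0|^2$ to the curve has a positive maximum at an interior point. There $u>0$, so the function is strictly plurisubharmonic, which is impossible. ∎

Since $\varphi$ tends to zero at $D_\iota$, for each finite $t$ the seed glues to a structure $s$ below $t\varphi$ on a punctured neighborhood of $D_\iota$. We call a structure below $t\varphi$ on $\mathbb P^2\setminus D_\iota$ *admissible* if, for every $t'<t$, it coincides with $s$ below $t'\varphi$ near $D_\iota$.

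**Proposition 3.3.** *For every $t\in(0,\infty]$ there is a unique admissible structure below $t\varphi$.*

*Proof.* Suppose that two admissible structures differ. Then $f/\varphi$ attains a minimum less than $t$ on $\mathbb P^2\setminus D_\iota$. This contradicts Lemma 2.4 and (3.2), so uniqueness holds.

For $t=\infty$, admissibility does not depend on $\chi$. So it suffices to prove existence for one $\chi$. The charges of non-zero mass form a second countable manifold. By Sard's theorem we can choose $\chi$, a small linear function in an embedding $\mathbb P^2\subset\mathbb R^N$, such that $\log h_\gamma$ is a Morse function on this manifold. By (3.2) its critical points have index at least two. Hence:

(∗) If $h_\gamma(z_0)=t>0$, then $z_0$ has arbitrarily small neighborhoods in which $\{h_\gamma<t\}$ is non-empty and connected.

For small $t$, the structure $s$ has no active charge of level less than $t$ on a fixed compact shell $\{\eta\le\varphi\le2\eta\}$. Extending it by zero gives an admissible structure. By uniqueness, existence for all $t'<t$ implies existence for $t$. It remains to extend an admissible structure $a$ below $t\varphi$, with $t<\infty$, to a larger cutoff.

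*Step 1: $a=s$ below $t\varphi$ near $D_\iota$.* Let $f$ be the difference function of $a$ and $s$ below $t\varphi$, and put $u=\log(t\varphi/f)\ge0$. By admissibility, $u$ extends continuously by zero to $D_\iota$. By Lemma 2.4 and (3.2), Lemma 3.2 applies in the standard affine charts at all points $z_0$ near $D_\iota$ with $u(z_0)>0$, with fixed constants $c$ and $\rho$.

Apply it to the curve $\{\psi=\psi(z_0)\}$. If $z_0$ is close enough to $D_\iota$, then $|\psi|$ is so small on this curve that $u<c\rho^2$ on its part in the ball. Hence $u(z_0)=0$.

*Step 2: near any $z_0\notin D_\iota$, only finitely many classes are active.* Take a coordinate ball of radius $3\rho$ about $z_0$ whose closure misses $D_\iota$. Choose $\eta>0$ such that all active charges over it have level at least $\eta$, and such that $t\exp(-c\rho^2)\le t-\eta$. By (W1), only finitely many classes are active over the ball with level at most $t-\eta$. Let $\Pi$ be the finite set of sums of at most $t/\eta$ of them.

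A class $\gamma\notin\Pi$ has no decomposition at any point of $\{h_\gamma<t\}$. So $a(\gamma)$ is constant on each component of this set. It vanishes where $h_\gamma\le t-\eta$. Every component that meets the ball of radius $\rho$ contains such a point. Indeed, otherwise we could apply Lemma 3.2 to the function equal to $\log(t/h_\gamma)$ on the component and to zero elsewhere. Hence $\gamma$ is not active over the smaller ball.

*Step 3: the germ of $a$ at $z_0\notin D_\iota$ extends uniquely beyond $t\varphi$.* Put $L=t\varphi(z_0)$. By Step 2 we may apply Lemma 2.2 to $a_{z_0}$, extended by zero in mass $L$. Let $a'$ be the result. We compare $a$ and $a'$ on the finitely many classes that are active for one of them near $z_0$.

- If $|Z_\gamma(z_0)|<L$, they coincide near $z_0$ by (W2).
- If $|Z_\gamma(z_0)|>L$, the class is above the cutoff $t\varphi$ near $z_0$.
- If $|Z_\gamma(z_0)|=L$, all summands of its decompositions at nearby points are of the first kind. So $a(\gamma)-a'(\gamma)$ is locally constant on $\{h_\gamma<t\}$. By (∗) it is a single, well-defined constant.

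By Lemma 2.2, adding these constants to $a'$ gives an extension of $a$, and no other choice does.

*Step 4: gluing.* At points of $D_\iota$ we extend $a$ by $s$, which is possible by Step 1. By the uniqueness in Step 3, all these germs are compatible. Since $\mathbb P^2$ is compact, they define an admissible structure below $t'\varphi$ for some $t'>t$. ∎

### 3.3. From planes to the whole base

*Proof of Theorem 3.1.* Let $T$ be the manifold of all maps $\iota$ satisfying (3.1). Let $a^\iota$ be the admissible structure with $t=\infty$. It does not depend on $\epsilon$, because admissibility for one exponent implies it for larger ones.

We first show that the $a^\iota$ form a structure on the complement of $\{\psi=0\}$ in $T\times\mathbb P^2$. Fix $\iota_0$ and a finite $t$. At each point of $\{\iota_0\}\times\mathbb P^2$ we have a germ on $T\times\mathbb P^2$ of a structure below $t\varphi$. At points of $D_{\iota_0}$ it is the pullback of the seed. At other points it is given by Lemma 2.2, from the values of $a^{\iota_0}$ up to mass $2t\varphi$.

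These germs are compatible, by admissibility and the uniqueness in Lemma 2.2. By compactness they define a structure below $t\varphi$ over $T'\times\mathbb P^2$, for a neighborhood $T'$ of $\iota_0$. If $T'$ is small, this structure is admissible on every fiber, so it equals $a^\iota$ there. This proves the claim.

Next consider the evaluation map
$$T\times(\mathbb C^3\setminus0)\to B\setminus D_3,\qquad(\iota,z)\mapsto\iota(z).$$
It is a submersion. For independent vectors $z,z'$, the values $\iota(z)$ and $\iota(z')$ of an equivariant map can be prescribed freely. Since $D_3$ has codimension at least three, a generic map with $\iota(z)=b\notin D_3$ satisfies (3.1). Each fiber of the evaluation map is therefore the complement of a proper analytic subset in an affine bundle over $\mathbb C^3\setminus0$. In particular it is non-empty and connected. As $Z$ is constant on the fibers, our structure descends to a wall-crossing structure $a$ on $B^\circ$.

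Finally, let $f$ be the difference function of $a$ and $s^p$. By construction, for every $\epsilon>0$ we have $f\ge|\psi|^\epsilon$ near each point of $D\setminus D_3$ in $U_p$. Hence $-\log f+2\epsilon\log|\psi|$ is plurisubharmonic and tends to $-\infty$ at $D$. Fill a neighborhood of $p$ by small parallel discs whose boundaries lie in a compact subset of $B^\circ$. Apply the maximum principle on these discs and let $\epsilon\to0$. This bounds $-\log f$ from above near $p$, so $a$ agrees with $s^p$ at $p$. ∎

## 4. Special Kähler geometry near the discriminant

The goal of this section is to show that the geometry is approximately conical about every point of $B$, however singular the discriminant is there.

We now take a conical family with $B=\mathbb C^r$, with $e=1$ and with a non-degenerate form. Put $V=\Gamma\otimes\mathbb R$. Define $Z=X+iY\in V\otimes\mathbb C$ by $Z_\gamma=\langle Z,\gamma\rangle$, and write $X_\gamma$, $Y_\gamma$ for the real and imaginary parts of $Z_\gamma$.

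**Definition 4.1.** The family is *special Kähler* if the following hold.

- The differential $dZ$ maps each tangent space of $B^\circ$ isomorphically onto a Lagrangian subspace $F_b\subset V\otimes\mathbb C$, on which $\frac i2\langle v,\bar v\rangle$ is positive definite.
- The function $K=\frac i2\langle Z,\bar Z\rangle=\langle X,Y\rangle$ extends to a continuous, strictly plurisubharmonic function on $B$.

We recall the standard consequences, see [Fr]. The map $Y$ gives local real coordinates on $B^\circ$, and $dX=J\,dY$ for a complex structure $J$ on $V$ that depends on the point. The Hodge metric $(\xi,\xi')=\langle J\xi,\xi'\rangle$ is the Kähler metric with potential $K$. It dominates a multiple of the Euclidean metric on bounded subsets of $B$. Its norm satisfies $|\langle\xi,\xi'\rangle|\le\|\xi\|\,\|\xi'\|$. By homogeneity $Z\in F_b$, so that $X=JY$ and $\|X\|^2=\|Y\|^2=K$.

For $p\in B$, let $I_p$ be the space of flat sections of $V$ over $U_p\setminus D$, where $U_p$ is a small ball about $p$. Let $\Lambda_p=I_p^\perp$ be its symplectic orthogonal. Both are rational. For $q\in U_p$ we have $I_p\subset I_q$ and $\Lambda_q\subset\Lambda_p$.

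**Proposition 4.2.** *There are vectors $Z(p)=X(p)+iY(p)\in I_p\otimes\mathbb C$ with the following properties, for $U_p$ small enough.*

- *i) Every $\mu\in I_p$ has bounded Hodge norm. The function $Z_\mu$ extends holomorphically to $U_p$, with value $\langle Z(q),\mu\rangle$ at $q$.*
- *ii) The functions*
$$K_p=\langle X-X(p),Y-Y(p)\rangle,\qquad H_p=\tfrac12K-\langle X(p),Y\rangle+\tfrac12K(p),$$
*evaluated at $q\in D$ by means of $Z(q)$, are continuous and vanish at $p$. Away from $p$ we have $0<H_p\le K_p\le3H_p$. Away from $D$ we have*
$$dH_p=\langle X-X(p),dY\rangle,\qquad\|Z-Z(p)\|^2\le \mathrm{const}\cdot K_p .$$
- *iii) There is a stratification of $B$ into $\mathbb C^*$-invariant complex manifolds, along which the $I_q$ form a local system and $Z(q)$ is holomorphic. The stratum through $q$ has real dimension at most $\dim I_q$.*

*Proof.* We work on a resolution, as in [TZ]. Choose it so that the preimages of $D$ and of $p$ are divisors whose union has normal crossings. Near a point over $p$, pass to a ramified cover with unipotent monodromy. By the nilpotent orbit theorem [Sch] there are coordinates $s_j$ and a real symplectic basis of $V$ in which $F=\{(u,\tau u)\}$, with
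$$\tau=\tau_0(s)+\sum_j\frac{\log s_j}{2\pi i}N_j,\qquad \operatorname{Im}\tau\ge c\Bigl(1+\sum_j\bigl|\log|s_j|\bigr|N_j\Bigr).\tag{4.1}$$
Here $\tau_0$ is holomorphic, the $N_j$ are positive semidefinite, and the monodromies are $(u,u')\mapsto(u,u'+N_ju)$. We number the coordinates so that $\{s_1=0\}$ lies over $p$. The Hodge norm satisfies
$$\|(u,\tau u)\|^2=2\,\bar u^T(\operatorname{Im}\tau)u,\qquad\|(0,u')\|^2=\bar u'^T(\operatorname{Im}\tau)^{-1}u'.\tag{4.2}$$

*The vector $Z(p)$.* Write $Z=(u,\tau u)$. Since $dZ$ has values in $F$, we have $d\tau\cdot u=0$. Since $K=\bar u^T(\operatorname{Im}\tau)u$ is bounded, $u$ is holomorphic on the polydisc, and $N_ju=0$ on $\{s_j=0\}$. Hence $Z$ extends continuously to every closed sector with bounded $\arg s_j$. The extension is holomorphic along each coordinate stratum.

On $\{s_1=0\}$ the function $K$ is constant. Its Levi form there is $d\bar u^T(\operatorname{Im}\tau)du\ge c|du|^2$, where the term with $N_1$ drops out. So $Z$ equals a constant $(u_p,u_p')$ on this divisor, and $N_ju_p=0$ for all $j$. These constants glue along the connected fiber over $p$ to a flat section $Z(p)$.

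Real analytic arcs lift to the charts after reparametrization. So $Z(p)$ is the limit of $Z$ along every such arc in $B^\circ$ that ends at $p$. In particular, the value of $Z$ at any point of a chart over $q$ is $Z(q)$.

*Part i).* An invariant vector $(v,v')$ has $N_jv=0$. It equals $(v,\tau v)+(0,v'-\tau_0v)$, which is bounded by (4.1) and (4.2). So $Z_\mu$ is bounded and extends. The continuity claims in ii) follow. The formula for $dH_p$ follows from $dK=2\langle X,dY\rangle$.

*The estimates in ii).* Put $w=u-u_p$, $\zeta=u_p'-\tau_0u_p$ and $W=\langle Z(p),Z\rangle$. These are holomorphic and vanish on $\{s_1=0\}$. Direct computation gives
$$Z-Z(p)=(w,\tau w)-(0,\zeta),\qquad K_p-2H_p=\operatorname{Im}W,$$
$$d\zeta=d\tau\cdot w,\qquad dW=-\zeta^Tdw .$$
After further blow-ups, which preserve (4.1), we may assume that $w=s^\alpha w_0$ with $w_0(0)\neq0$ and $\alpha_1>0$. Integrating in $s_1$ gives
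$$|\zeta|\le \mathrm{const}\cdot|s^\alpha|\,(|N_1w_0|+|s_1|),\qquad|W|\le \mathrm{const}\cdot|s^\alpha|^2\,(|N_1w_0|+|s_1|).$$
On the other hand, by (4.1),
$$E:=\bar w^T(\operatorname{Im}\tau)w\ge c\,|s^\alpha|^2\bigl(1+\bigl|\log|s_1|\bigr|\,|N_1w_0|^2\bigr).$$
Thus $\|(0,\zeta)\|^2$ and $W$ are $o(E)$ as $s_1\to0$. It follows that each of $K_p$, $2H_p$ and $\frac12\|Z-Z(p)\|^2$ equals $E\,(1+o(1))$. Finitely many charts cover the fiber over $p$.

It remains to see that $K_p$ vanishes only at $p$. Its zeros in a chart lie on the divisors $\{s_j=0\}$ with $\alpha_j>0$. On such a divisor $Z=Z(p)$, so $K$ is constant. Since $K$ is strictly plurisubharmonic, the divisor is mapped to the point $p$.

*Part iii).* Start with an invariant Whitney stratification of $(B,D)$. Over a dense Zariski open subset of each stratum, a fixed resolution has local holomorphic sections into a coordinate stratum. So $Z(q)$ is holomorphic on such a subset, which we may take to be invariant by homogeneity. We refine the stratification by induction on dimension.

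By ii), we have $Y(q')\ne Y(q)$ for all $q'\ne q$ close to $q$ in its stratum. So $Y$ is locally a real analytic map from the stratum to $I_q$ with discrete fibers. This gives the dimension bound. ∎

**Lemma 4.3.** *Let $v=-\log(-\log|\psi|)$. Then $1+\|dv\|^2$ is integrable for the Kähler volume on compact subsets of $\{|\psi|<1\}\subset B$.*

*Proof.* The function $v$ is plurisubharmonic, and $dd^cv=dv\wedge d^cv$ away from $D$. Since $K$ is locally bounded, $(dd^cK)^r$ and $dd^cv\wedge(dd^cK)^{r-1}$ have locally finite mass by the Chern–Levine–Nirenberg inequalities [Dem, III.3]. ∎

## 5. Attractor flows and positivity

In this section we show that positivity near the general points of the discriminant implies positivity everywhere.

**Theorem 5.1.** *Consider a wall-crossing structure on a special Kähler conical family. Suppose that near each general point $q\in D$, the charges of sufficiently small mass have $\Omega\in\mathbb N[y^{\pm1}]$, and have $\Omega=0$ unless $\gamma\in\Lambda_q$. Then $\Omega_b(\gamma)\in\mathbb N[y^{\pm1}]$ whenever $\Omega(\gamma)$ is constant near $b$.*

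We call a charge $(b,\gamma)$ *bad* if $\Omega(\gamma)$ is constant near $b$, with a value outside $\mathbb N[y^{\pm1}]$. This condition is open and $\mathbb C^*$-invariant. A charge is *real* if $Z_\gamma(b)>0$.

**Lemma 5.2.** *For each $p\in B$ there is $\epsilon_p>0$ such that, after shrinking $U_p$, every active charge over $U_p$ of mass less than $\epsilon_p$ lies in $\Lambda_p$.*

*Proof.* Let $f$ be the least mass of an active class outside $\Lambda_p$. By Lemma 2.4, $-\log f$ is plurisubharmonic on $U_p\setminus D$. By hypothesis it is bounded above near general points of $D$. So it extends to $U_p$ and is bounded above near $p$. ∎

### 5.1. Two flows

Fix $p$, and write $I=I_p$ and $\Lambda=\Lambda_p$. For a subspace $I'$ we write $Y|_{I'}$ for the functional $\mu\mapsto Y_\mu$ on $I'$. For $\gamma\in\Lambda$ we consider the differential equation
$$\dot Y=-\gamma+c\,PY,\qquad c=X_\gamma/\kappa,\tag{5.1}$$
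on an open set $O$ that is relatively compact in $U_p$. There are two versions.

- The *attractor flow* has $P=0$, $\kappa=1$ and $O=\{H_p<h\}$, for small $h$.
- The *level flow* is defined when $\Lambda$ is symplectic of dimension at least four. Here $P$ is the projection onto $\Lambda$ along $I$, and $\kappa=\langle X,PY\rangle$. The set $O$ is defined by conditions on $Y|_I$ and $H_p$, and we require $\kappa>0$ on $\overline O$.

By Proposition 4.2 i), $\kappa$ is continuous across $D$ and $\|PY\|$ is bounded. Along both flows we have
$$\dot Y_\beta=-\langle\gamma,\beta\rangle+c\,Y_{P\beta},\qquad\dot c=-\|\dot Y\|^2/\kappa .\tag{5.2}$$
The first formula is clear, and so is the second for the attractor flow. For the level flow, $\langle X,\dot Y\rangle=0$ by the choice of $c$. Hence $\dot\kappa=(\dot Y,PY)$, and
$$\kappa\,\dot c=(\dot Y,\gamma)-c\,(\dot Y,PY)=-\|\dot Y\|^2 .$$

Both flows preserve $Y|_I$ and the equation $Y_\gamma=0$. Since $\dot H_p=\langle X,\dot Y\rangle$, the attractor flow decreases $H_p$ and the level flow preserves it. So both are flows on the manifold
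$$\mathcal W=\{(b,\gamma)\text{ real}:\ b\in O\setminus D,\ \gamma\in\Lambda,\ c<\epsilon_p/\sup\nolimits_O\kappa\}.$$
A forward flow line can end in finite time only by approaching $D$ or mass zero. We give $\mathcal W$ the Lebesgue measure of the coordinates $Y$.

### 5.2. Descents

We call $(b,\gamma)\in\mathcal W$ *generic* if $Y_\beta(b)\ne0$ for all integral $\beta\in\Lambda\setminus\mathbb R\gamma$ with $\langle\gamma,\beta\rangle=0$. Almost every charge is generic, and by (5.2) the flows preserve this condition.

At a generic charge, the lattice $\{\beta\in\Lambda\cap\Gamma:Y_\beta=0\}$ either has rank one, or is a lattice $\Gamma_2$ of rank two with non-zero form. In the first case $\Omega(\gamma)$ is locally constant, by Lemma 5.2 and (2.1). In the second case we speak of a *joint*. All real charges in $\Gamma_2$ at that point are then generic.

By (5.2), the flow line of any such charge $\gamma'$ crosses $\{Y|_{\Gamma_2}=0\}$ transversally. Along it we have $Y|_{\Gamma_2}=\sigma\langle\gamma',\cdot\rangle$, where $\sigma$ changes from positive to negative. For $\alpha,\beta\in\Gamma_2$ this gives
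$$\operatorname{Im}(\bar Z_\alpha Z_\beta)=\sigma X_{\gamma'}\langle\alpha,\beta\rangle .$$
So the clockwise order is the decreasing order of Section 2.3 before the joint, and the increasing order after it. By (W2), the invariants $\Omega^+$ before the joint and $\Omega^-$ after it are related by (2.3), up to the mass of $\gamma$.

The value $\Omega^+(\gamma)$ depends only on the values $\Omega^-(\beta)$ for the $\beta$ that occur when $\gamma$ is written as a sum of one or more real classes with $\Omega^-\neq0$. We may set the other values to zero. Theorem 2.6 then shows that if $\Omega^+(\gamma)\notin\mathbb N[y^{\pm1}]$, then $\Omega^-(\beta)\notin\mathbb N[y^{\pm1}]$ for one of these summands $\beta$.

Now start at a generic bad charge and follow its flow line. By (W1), $\Omega(\gamma)$ changes only at a discrete set of joints. At the first joint after which $\gamma$ is no longer bad, switch to a bad summand $\beta\ne\gamma$ as above, and repeat. We call the resulting path $b(t)$, for $0\le t<t_\infty\le\infty$, a *descent*. Either it has infinitely many switches, or it ends with a maximal flow line.

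Bad charges are dense along a descent. The function $c$ decreases, also at the switches, to a limit $c_\infty\geq0$. Hence the losses of mass at the switches are summable, and by (5.2)
$$\int_0^{t_\infty}\|\dot Y\|^2dt<\infty .\tag{5.3}$$

**Proposition 5.3.** *For both flows and for almost every bad charge in $\mathcal W$, all descents from it have $c_\infty=0$.*

*Proof.* Consider a descent with $c_\infty>0$. In Steps 1–4 we show that a final part of it lies in a fixed null set.

*Step 1: the descent converges to a point $q\in O$.* If $t_\infty<\infty$, it has finite length by (5.3). For the attractor flow this is always the case, since $\|\dot Y\|\ge X_\gamma/\|X\|\ge c_\infty/\sqrt K$.

For the level flow with $t_\infty=\infty$, let $A$ be the connected set of limit points. Let $b(t_k)\to q\in A$ with $t_k\to\infty$. By (5.3), the length of the path on $[t_k,t_k+1]$ tends to zero. For integral $\mu\in I_q\cap\Lambda$ we have
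$$|c\,Y_\mu-\langle\gamma,\mu\rangle|=|\dot Y_\mu|\le\|\mu\|\,\|\dot Y\| .$$
Hence $c_\infty Y_\mu(q)\in\mathbb Z$.

Choose $q\in A$ with $\dim I_q$ maximal. For $q'\in A$ near $q$ we have $I_{q'}=I_q=I\oplus(I_q\cap\Lambda)$. The functional $Y|_{I_q}$ has the same value at $q$ and $q'$: on $I$ it is conserved, and on $I_q\cap\Lambda$ its possible values are discrete. Since $X(q')-X(q)\in I_q$, this gives $K_q(q')=0$, so $q'=q$. Thus $q$ is isolated in $A$, and $A=\{q\}$.

*Step 2: the central charge converges.* Discard an initial part, so that the descent lies in $U_q$ and all losses of mass are less than $\epsilon_q$. By Lemma 5.2 the class $\gamma$ now changes only by elements of $\Lambda_q$. So the functional $\langle\gamma,\cdot\rangle$ on $I_q$ is constant. We claim that
$$\langle Z(q),\gamma\rangle=\lim Z_\gamma(b(t))=c_\infty\kappa(q)>0.\tag{5.4}$$
This is clear for $q\in B^\circ$, where $\Lambda_q=0$. For $q\in D$, equation (5.1) and Proposition 4.2 ii) give
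$$|\langle Z-Z(q),\gamma\rangle|\le \mathrm{const}\cdot\sqrt{K_q}\,(\|\dot Y\|+1).$$
If (5.4) fails, then $\sqrt{K_q}\,\|\dot Y\|$ is eventually bounded below by a positive constant. Then
$$\Bigl|\frac d{dt}\log K_q\Bigr|\le \mathrm{const}\cdot\frac{\|\dot Y\|}{\sqrt{K_q}}\le \mathrm{const}\cdot\|\dot Y\|^2 .$$
By (5.3) this contradicts $K_q\to0$.

*Step 3: the case that $\gamma$ never lies in $I_q$.* Put $I'=I_q\cap\gamma^\perp$. By (5.4) this is a hyperplane in $I_q$ that contains $Y(q)$. It also contains $I$.

Suppose that the radical of $I'$ contains an integral vector $\nu\ne0$. Then $\nu\in\Lambda$, and $|Y_\nu|$ is non-decreasing by (5.2). Its limit is $|\langle Y(q),\nu\rangle|=0$. So $Y_\nu=0$ along the descent, contrary to genericity.

Hence $\dim I'$ is even. The stratum of $q$ has even real dimension, so by Proposition 4.2 iii) this dimension is at most $\dim I'$. On the stratum, the function $\langle Y(\cdot),\gamma\rangle$ vanishes at $q$. By (5.4) it has non-zero derivative along the circle action. Thus $q$ lies in a submanifold $S'$ of the stratum with $\dim S'<\dim I'$.

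For the attractor flow, or if $I'=I$, put $\Psi=Y|_{I'}$. Otherwise put
$$\Psi=\bigl(Y|_I,\ \mathbb R_{>0}\cdot Y|_{I'\cap\Lambda},\ H_p\bigr).$$
The middle functional is non-zero by genericity, and along the descent it is multiplied by factors at least one. In both cases $\Psi$ is constant along the descent, is continuous at $q$, and is smooth on $S'$ near $q$. Its target has dimension $\dim I'$.

Moreover $\Psi$ is a submersion on $\mathcal W$ wherever $\gamma\notin I'$. Indeed $Y|_{I'}$ is one. For the level flow, the vector $PY$ is tangent to $\mathcal W$, preserves the first two components of $\Psi$, and has $dH_p(PY)=\kappa>0$.

Consequently the descent lies in the null set $\Psi^{-1}(\Psi(S'))$. Countably many such sets suffice, because $I'$ is rational and each stratum is covered by countably many $U_q$.

*Step 4: the case that $\gamma\in I_q$ at some time.* A further switch is impossible. Its lattice $\Gamma_2$ would be spanned over $\mathbb Q$ by $\gamma\notin\Lambda_q$ and an element of $\Lambda_q$, so it would be isotropic. Thus the descent ends with a maximal flow line, and $Z_\gamma$ is holomorphic near $q$. The flow line eventually stays in
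$$W_\gamma=\{b\in O\setminus D\text{ near }q:\ Z_\gamma(b)\in(\eta,\infty)\},\qquad\text{for some }\eta>0 .$$

Scale $\psi$ so that $|\psi|<1$ near $q$. Small rotations of $W_\gamma$ are disjoint, and the function $v$ of Lemma 4.3 and the Kähler metric are invariant under rotation. So Lemma 4.3 and Fubini's theorem show that $1+\|dv\|$ is integrable on $W_\gamma$.

The vector field (5.1) has bounded norm on $W_\gamma$, by Proposition 4.2 i). For the attractor flow its divergence is zero. For the level flow we have $dc(PY)=-c-(PY,\dot Y)/\kappa$, so the divergence on $W_\gamma$ is
$$(\dim\Lambda-2)\,c-(PY,\dot Y)/\kappa .\tag{5.5}$$
In both cases it is bounded. Therefore $v$ has finite variation over bounded time intervals along almost every flow line in $W_\gamma$. Such a line does not reach $D$ in finite time. By maximality, the lines with $t_\infty<\infty$ thus form a null set.

If $t_\infty=\infty$, we are dealing with the level flow, and $\int_0^t\|\dot Y\|=O(\sqrt t)$ by (5.3). Since $\dim\Lambda\ge4$ and $c_\infty>0$, the Jacobian of the flow tends to infinity by (5.5). As $W_\gamma$ has finite measure, Fatou's lemma shows that these lines form a null set too. Again countably many sets $W_\gamma$ suffice.

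*Step 5: the starting points.* Let $N_0$ be the union of the flow lines that contain a segment inside the null set just found. It is null by Fubini's theorem. Let $N_{k+1}$ be the union of the flow lines through a joint $(b,\gamma)$ such that $(b,\beta)\in N_k$ for some $\beta\in\Gamma_2$. The submanifold $\{Y|_{\Gamma_2}=0\}$ is a cross-section for the flows of both $\gamma$ and $\beta$. So all $N_k$ are null, by induction. Every descent with $c_\infty>0$ starts in $\bigcup_kN_k$. ∎

### 5.3. Excluding massless limits

*Proof of Theorem 5.1.* Suppose that there is a bad charge. Let $\mathcal A\subset B$ be the closed set of limits of real bad charges whose masses tend to zero. By scaling, $0\in\mathcal A$. By hypothesis, $\mathcal A$ lies in an analytic subset $D_2$ of codimension at least two. Choose $p\in\mathcal A$ with $\dim I_p$ maximal.

We first use the attractor flow at $p$. The bad charges form a non-empty open subset of $\mathcal W$. By Proposition 5.3, almost every one of them, say $(b,\gamma)$, has a descent that accumulates at a point $q\in\mathcal A$. By maximality $I_q=I$, and by conservation
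$$Y(q)|_I=Y(b)|_I .\tag{5.6}$$
We draw three conclusions.

First, $\gamma\notin I$. Otherwise the descent has no switches, and $Z_\gamma$ is a holomorphic function on $U_p$ that vanishes at $q$. All commutators in (2.1) vanish for $\gamma$ and its divisors, by Lemma 5.2 and because $\gamma$ is orthogonal to $\Lambda$. So $\Omega(\gamma)$ is constant, away from $D$, on the component of $\{|Z_\gamma|<\epsilon_p\}$ that contains $b$ and $q$. The zero divisor of $Z_\gamma$ near $q$ then lies in $\mathcal A\subset D_2$, which is impossible.

Second, $I$ is symplectic, and hence so is $\Lambda$. Indeed, a non-zero integral vector $\nu\in I\cap\Lambda$ would satisfy $Y_\nu(b)=\langle Y(q),\nu\rangle=0$, contrary to genericity.

Third, $\dim\Lambda\ge4$. The map $Y|_I$ is a submersion on $\mathcal W$ at $(b,\gamma)$. By (5.6) the image of $D_2\cap U_p$ under this real analytic map has positive measure. So $\dim I\le2r-4$.

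We now replace $p$ by one of these points $q$. Its descent provides real bad charges of arbitrarily small mass, arbitrarily close to $p$, in the slice $Y|_I=Y(p)|_I$. Choose such a charge $(b,\gamma)$ of mass less than $\epsilon_p/4$, and put $h=H_p(b)$. For $b$ close to $p$, the set
$$\mathcal L=\{Y|_I=Y(p)|_I,\ H_p=h\}$$
is compact. On it $PY=Y-Y(p)$, so $\kappa=K_p\in[h,3h]$.

No point $q'\in\mathcal L$ lies in $\mathcal A$. Otherwise $I_{q'}=I$ by maximality, so that $PY(q')=0$ and $\kappa(q')=0$. Hence $\mathcal L$ has a neighborhood $O$, defined by conditions on $Y|_I$ and $H_p$, such that $\overline O\cap\mathcal A=\emptyset$ and $h/2\le\kappa\le4h$ on $\overline O$.

Consider the level flow on $O$. Its manifold $\mathcal W$ contains $(b,\gamma)$, and hence a non-empty open set of bad charges. By Proposition 5.3 some descent has mass tending to zero. Its limit points lie in $\overline O\cap\mathcal A$, a contradiction. ∎

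## 6. BPS invariants of spectral curves

It remains to construct a seed for the Hitchin base and to check the hypotheses of Theorems 3.1 and 5.1.

### 6.1. Local models for double points

Let $B_k=\mathbb C^k$ be the space of curves $w^2=Q(z)$, where $Q=z^{k+1}+u_2z^{k-1}+\dots+u_{k+1}$. Let $\Gamma$ be the first homology of the affine curve, and put $Z_\gamma=\int_\gamma w\,dz$. The action $(z,w)\mapsto(t^2z,t^{k+1}w)$ makes this a conical family.

These families model all reduced double points. Consider a holomorphic family of curves in coordinates $(x,\lambda)$, with central charge $\int\lambda\,dx$, near a reduced double point of the fiber over $p$. A shear $x\mapsto x+c\lambda$ changes $\lambda\,dx$ by an exact form. After such a shear, Weierstrass preparation gives the equation
$$(\lambda-h_b(x))^2=R_b(x),$$
where $R_p$ has a zero of some order $k+1$. By [HuM, Proposition 3.1], the differentials $Q\,dz^2$ form the universal deformation of $z^{k+1}dz^2$. So $R_b\,dx^2=Q_b\,dz^2$ for a holomorphic map $b\mapsto Q_b\in B_k$ and a coordinate $z$ that depends holomorphically on $b$. Since $h_b\,dx$ is exact, the resulting map of homology lattices preserves the central charge. It also preserves the intersection form.

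Suppose now that all singular points of the fiber over $p$ are reduced double points, and that the corresponding $B_k^\circ$ carry normalized wall-crossing structures. We pull these back, push them forward to the lattice of the family, and add them. Cycles at different singular points are disjoint, so this is a structure near $p$, and it is normalized. We call it a *local model* at $p$.

**Lemma 6.1.** *Every $B_k^\circ$ carries a normalized wall-crossing structure.*

*Proof.* For $k=1$, put $\Omega=1$ on the two generators of $\Gamma$.

For $k=2$, let $\Omega(\gamma)$ be the number of saddle connections of $Q\,dz^2$ of class $\pm\gamma$. The chamber structure is well known, see [GMN1, Section 9.4] or [BS, Section 12.1]. There are two or three saddle connections. Each wall has the form $Z_\beta/Z_\alpha>0$, for saddle classes with $\langle\alpha,\beta\rangle=1$. The third class $\alpha+\beta$ is present on the side $\operatorname{Im}(Z_\beta/Z_\alpha)>0$. (The sign can be read off at $Q=z^3-1$ from the Riemann bilinear relations.) On the wall we define the ray factor to be either side of (2.4), so that (W2) holds. Near a nodal cubic, the only short saddle connection joins the two colliding zeros, so the structure is normalized.

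For $k\ge3$ we use induction. Local models exist at all points of the discriminant other than $0$. They agree at nodal curves, which are general in the discriminant. Hence they form a seed with $D_3=\{0\}$, and Theorem 3.1 applies. ∎

### 6.2. The discriminant of the Hitchin base

Let $D_2\subset D$ be the locus of spectral curves with a singular point that is not a node. Let $D_3\subset D_2$ be the locus of curves that are non-reduced or have a point of multiplicity at least three. Both are closed, analytic and invariant.

**Lemma 6.2.** *In every fiber $B_C$, the set $D_3$ has codimension at least three and $D_2$ has codimension at least two. The set $D$ is a hypersurface that contains no fiber.*

*Proof.* Spectral curves of degree $m\ge1$ without trace condition form a space of dimension $m^2(g-1)+1$. A non-reduced curve contains twice a curve of some degree $m$. The resulting locus has codimension $3m^2(g-1)$ if $n=2m$, and $(4mn-5m^2)(g-1)-1$ if $n>2m$. Both numbers are at least three.

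Write $G(x,\lambda)$ for the local equation of $\Sigma_b$. Consider the conditions
$$G=G_\lambda=G_{\lambda\lambda}=0,\qquad G_x=G_{x\lambda}=0.\tag{6.1}$$
They require $n\ge3$. They hold at every point of multiplicity at least three, and at every singular point with $G_{\lambda\lambda}=0$ that is not a node.

Fix $x$. The first three equations impose codimension two on the values $\phi_k(x)$, and they leave finitely many choices of $\lambda$. The last two impose two independent linear conditions on the derivatives $\phi_k'(x)$. By Riemann–Roch, $\omega_C^k$ separates 1-jets at $x$, unless $k=g=2$ and $x$ is a Weierstrass point. So for fixed $x$ the codimension is at least four, apart from finitely many $x$. At those it is at least three, since $\phi_n'(x)$ is still free. Hence (6.1) has a solution only in codimension at least three. This proves the claim on $D_3$.

For $D_2$ it remains to treat singular points with $G_{\lambda\lambda}\ne0$. Fix $\phi_2,\dots,\phi_{n-1}$, and with them the curve $G_\lambda=0$. A singularity other than a node at a given point of this curve determines the 2-jet of $\phi_n$. Unless $n=g=2$, the bundle $\omega_C^n$ separates 2-jets, so the codimension is at least $3-1=2$. If $n=g=2$, a zero of order at least three occurs only for squares of one-forms with a double zero. These form six lines in $\mathbb C^3$.

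Finally, a generic spectral curve over $C$ is smooth by Bertini's theorem. The space of pairs consisting of $b$ and a singular point of $\Sigma_b$ is cut out by three equations, so its components have dimension at least $\dim B-1$. It is proper over $B$ and finite outside $D_3$. Its part over $D_3$ has dimension at most $\dim B-2$. So its image $D$ has pure codimension one. ∎

### 6.3. The wall-crossing formula

*Proof of Theorem 1.1.* Scaling the cotangent fibers makes $B$ a conical family with $e=1$. By Lemma 6.1 there is a local model at every point of $D\setminus D_3$. These models and their translates are normalized, so they agree at all points of $D\setminus D_2$. By Lemma 6.2 they form a seed.

Theorem 3.1 now gives a normalized wall-crossing structure. It also gives uniqueness, both on $B^\circ$ and on each $B_C^\circ$.

Each $B_C$ is special Kähler. By Poincaré duality, $Z$ is the cohomology class of $\lambda$. Its derivative is the class of the holomorphic form
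$$\dot\lambda=-\sum\nolimits_k\dot\phi_k\lambda^{n-k}/G_\lambda .$$
This identifies the tangent space with the space of trace-free holomorphic one-forms on $\Sigma_b$, see [Hit], which is a positive Lagrangian subspace. If $\lambda_1,\dots,\lambda_n$ are the local branches of $\lambda$, then $K=\int_C\sum_j|\lambda_j|^2$, which is continuous on $B_C$. Its Levi form on $B_C^\circ$ is $\int_C\sum_j|\dot\lambda_j|^2$. Since $\pm\phi_k$ is an elementary symmetric function of the $\lambda_j$, we have $|\dot\phi_k|\le\mathrm{const}\cdot\sum_j|\dot\lambda_j|$ on bounded subsets of $B_C$. So $K$ is strictly plurisubharmonic on all of $B_C$.

In particular, $\gamma\mapsto dZ_\gamma$ is injective on $\Gamma\otimes\mathbb R$, and Lemma 2.3 gives i) and ii).

Let $q\in D\setminus D_2$, with vanishing cycles $\delta_j$. By the Picard–Lefschetz formula, the monodromy around a small generic disc through $q$ is
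$$\mu\mapsto\mu\pm\sum\nolimits_jm_j\langle\mu,\delta_j\rangle\delta_j,\qquad m_j>0 .$$
Pairing with $\mu$ shows that every invariant vector is orthogonal to all $\delta_j$. Thus $\delta_j\in\Lambda_q$, and the normalization gives the hypothesis of Theorem 5.1. On a ray of rank one, $\Omega(\gamma)$ is locally constant by (2.1). So it lies in $\mathbb N[y^{\pm1}]$.

Finally, the substitution $y\mapsto y^{-1}$, with all $x^\gamma$ fixed, is an anti-automorphism of the quantum torus. Composed with inversion, it preserves ordered products and replaces $\Omega(\gamma;y)$ by $\Omega(\gamma;y^{-1})$ in (1.1). The result is again a normalized wall-crossing structure. By uniqueness it is the same one, which completes the proof of iii). ∎
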